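\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{enumitem}
\setenumerate[1]{label=(\alph*), ref=(\alph*)}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{quest}[thm]{Question}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cconv}{\mathop{\overline{\mathrm{conv}}}\nolimits}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sign}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\cof}{cof}

\begin{document}

\title[Asymptotic convexity and a problem of Huff]{Asymptotic convexity, delta-points\\ and a problem of Huff}
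\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We study renormings of Banach spaces by asymptotically uniformly convex
  (AUC) norms. A problem of Huff from 1980 asks whether a space whose weak
  Szlenk index is finite at every scale has an equivalent uniformly
  Kadec--Klee norm. We show that the answer is negative. The counterexample is
  a twisted sum of $\ell_2$ and the predual of the James tree space, so having
  an equivalent AUC norm is not a three-space property. It can be renormed so
  that its unit ball is the closed convex hull of points which are both
  Daugavet-points and super $\Delta$-points.

  We also give a counterexample which is a separable dual space. Finally we
  construct AUC spaces on which every equivalent norm has a modulus of
  asymptotic convexity smaller, near zero, than a prescribed function. Thus
  Pisier's power type theorem has no analogue for AUC norms.
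\end{abstract}

\maketitle

\section{Introduction}

Daugavet- and $\Delta$-points were introduced in \cite{AHLP}, and their
relation to asymptotic geometry was first examined by Abrahamsen, Lima, Martiny
and Perreau \cite{ALMP}. They proved that there are no $\Delta$-points in
asymptotically uniformly smooth (AUS) spaces, in reflexive asymptotically
uniformly convex (AUC) spaces, in the James tree space $JT$, or in its predual
$JT_*$. General non-reflexive AUC spaces were beyond the reach of their methods.
The definitions we need are collected in Section~\ref{sec:prelim}.

The same difficulty runs through the theory of asymptotic convexity. Much of
that theory is obtained by duality from asymptotic smoothness, and so concerns
the weak$^*$ topology of a dual space. The main instance is renorming. When Huff
\cite{Huff} introduced the uniform Kadec--Klee property (UKK), the sequential
form of AUC, he showed that a space with an equivalent UKK norm has a finite
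weak Szlenk index at every scale. Whether the converse holds is known as Huff's
problem, see \cite{Lan,KOS}.

Knaust, Odell and Schlumprecht \cite{KOS} solved the weak$^*$ version of the
problem for separable duals, and with it the separable reflexive case. Their
norm has a modulus of power type. The optimal exponents were found in
\cite{GKL}, and separability was removed in \cite{Raja}. Brooker and Lancien
\cite{BL} then showed that AUS renormability is a three-space property. These
are the asymptotic counterparts of the theorems of Enflo \cite{Enf}, Pisier
\cite{Pis}, and Enflo, Lindenstrauss and Pisier \cite{ELP} on uniform convexity.
For the weak topology of a general Banach space they leave three questions.
\begin{enumerate}[label=(\arabic*)]
\item Does a finite weak Szlenk index at every scale give an equivalent UKK, or
  AUC, norm?
\item Does every AUC space have an equivalent AUC norm with a modulus of power
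  type?
\item Is the existence of an equivalent AUC norm a three-space property?
\end{enumerate}
The natural test case is $JT_*$. It has the point of continuity property
\cite{BR} but fails the Radon--Nikod\'ym property (RNP), so it embeds in no
separable dual. However, Girardi \cite{Gir} proved that $JT_*$ is AUC. We refer
to \cite{BLP} for recent work on the indices involved. We are not aware of an
earlier answer to any of the three questions.

In this paper we answer all three in the negative. The obstruction that the
index misses can be expressed with $\Delta$-points. A single such point says
nothing about the isomorphic class of an infinite dimensional space
\cite{AALMPPV}, see also \cite{HLPV}. But a space whose unit ball is generated
by super $\Delta$-points has no equivalent AUC norm, and we show that this can
happen when the index is as small as that of a Hilbert space.

The paper is arranged as follows. Section~\ref{sec:prelim} fixes the terminology
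and explains the obstruction just mentioned.

In Section~\ref{sec:twisted} we construct twisted sums of $\ell_2$ and subspaces
of $JT_*$, and prove that their skipped block sequences satisfy two-sided
$\ell_2$ estimates. This rests on a truncation lemma for functions on a tree.

In Section~\ref{sec:huff} we answer (1) and (3). We obtain a space $X$ with
separable dual and index of order $\eps^{-2}$ which has no equivalent UKK norm,
and not even an asymptotically midpoint uniformly convex one
(Theorem~\ref{thm:huff}). Its quotient by a copy of $\ell_2$ is $JT_*$. After
renorming, its unit ball is the closed convex hull of points which are both
Daugavet-points and super $\Delta$-points (Theorem~\ref{thm:delta}).

In Section~\ref{sec:dual} we show that the failure of the RNP is not to blame.
There is a counterexample $Z$ to Huff's problem with $Z^{**}=Z\oplus\ell_2$, and
it is isomorphic to a separable dual space (Theorem~\ref{thm:dual}).

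In the last section we answer (2). Given any positive non-decreasing function
$\psi$, we find an AUC space on which the modulus of every equivalent norm is
$o(\psi)$ at zero (Theorem~\ref{thm:power}).

\section{Preliminaries}
\label{sec:prelim}

All Banach spaces are real. We write $B_X$ and $S_X$ for the unit ball and the
unit sphere of $X$, and $\cof(X)$ for the family of its closed subspaces of
finite codimension.

For $x\in S_X$ let $\Delta_\eps(x)=\{y\in B_X:\norm{x-y}\ge 2-\eps\}$. The point
$x$ is a \emph{Daugavet-point} if $\cconv\Delta_\eps(x)=B_X$ for all $\eps>0$,
and a \emph{$\Delta$-point} if $x\in\cconv\Delta_\eps(x)$ for all $\eps>0$. It
is a \emph{super $\Delta$-point} \cite{MPR} if it lies in the weak closure of
$\Delta_\eps(x)$ for all $\eps>0$.

For $\tau>0$ put
\begin{align*}
  \bar\delta_X(\tau)&=\inf_{x\in S_X}\ \sup_{Y\in\cof(X)}\ \inf_{y\in S_Y}\norm{x+\tau y}-1,\\
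  \tilde\delta_X(\tau)&=\inf_{x\in S_X}\ \sup_{Y\in\cof(X)}\ \inf_{y\in S_Y}\ \max_\pm\norm{x\pm\tau y}-1.
\end{align*}
The space is \emph{AUC} if $\bar\delta_X(\tau)>0$ for all $\tau>0$. The modulus
has \emph{power type} if $\bar\delta_X(\tau)\ge c\tau^p$ on $(0,1]$ for some
$c>0$ and $p<\infty$. The space is \emph{asymptotically midpoint uniformly
convex} (AMUC) \cite{DKRRZ} if $\tilde\delta_X(\tau)>0$ for all $\tau>0$. Since
$\bar\delta_X\le\tilde\delta_X$, AUC implies AMUC. The converse fails even up to
renorming, see for instance \cite{OAI}.

The function $\tau\mapsto\max_\pm\norm{x\pm\tau y}$ is non-decreasing on
$[0,\infty)$, and the distance from a weakly null sequence to any $Y\in\cof(X)$
tends to $0$. Hence $\tilde\delta_X$ is non-negative and non-decreasing, and
\begin{equation}\label{eq:mid}
  \liminf_n\max_\pm\norm{x\pm h_n}\ge\bigl(1+\tilde\delta_X(\tau)\bigr)\norm{x}
\end{equation}
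whenever $x\neq0$ and $(h_n)$ is weakly null with $\norm{h_n}\ge\tau\norm{x}$.

We say that $X$ has \emph{property $K(\tau,\delta)$} if $\norm{x}\le1-\delta$
whenever $x$ is the weak limit of a sequence $(x_n)\subset B_X$ with
$\norm{x_n-x}\ge\tau$ for all $n$. The space is \emph{UKK} if for every $\tau>0$
it has $K(\tau,\delta)$ for some $\delta\in(0,1)$. Passing to subsequences shows
that this agrees with Huff's definition by separated sequences. AUC implies UKK,
and the two are equivalent for spaces not containing $\ell_1$, see
\cite[Section~2]{ALMP}. So a space with separable dual and no equivalent AMUC
norm has no equivalent AUC or UKK norm either.

For a weakly closed bounded set $A\subset X$, let $s_\eps(A)$ be the set of
$x\in A$ such that $\diam(A\cap O)>\eps$ for every weak neighborhood $O$ of $x$.
The \emph{weak Szlenk index}, or weak fragmentability index, at scale $\eps$ is
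\begin{equation*}
  \Phi(X,\eps)=\inf\{n\in\mathbb N: s_\eps^n(B_X)=\emptyset\}\in\mathbb N\cup\{\infty\}.
\end{equation*}
A space is AUC if and only if for every $\eps>0$ there is $\delta>0$ with
$s_\eps(B_X)\subset(1-\delta)B_X$, see again \cite[Section~2]{ALMP}. By
iteration, a space with an equivalent AUC norm has $\Phi(X,\eps)<\infty$ for all
$\eps>0$. Huff's derived set consists of the weak limits of $\eps$-separated
sequences in $A$. It is contained in $s_{\eps/2}(A)$, so our upper bounds for
$\Phi$ also bound his index.

Let $(E_n)$ be a finite dimensional decomposition of $X$. Vectors
$x_1,\dots,x_m$ are \emph{blocks} if $x_k\in\sum_{n\in I_k}E_n$ for some finite
intervals $I_1<\dots<I_m$. They are \emph{skipped blocks} if moreover
$1+\max I_k<\min I_{k+1}$ for $k<m$. We call $(E_n)$ a \emph{skipped
$\ell_2$-decomposition} with constant $C$ if
\begin{equation*}
  C^{-1}\Bigl(\sum_k\norm{x_k}^2\Bigr)^{1/2}\le\Bigl\Vert\sum_kx_k\Bigr\Vert
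  \le C\Bigl(\sum_k\norm{x_k}^2\Bigr)^{1/2},
\end{equation*}
where the upper estimate is required for all blocks and the lower one for
skipped blocks. The upper estimate makes the decomposition shrinking, so $X^*$
is separable. The following is standard.

\begin{lem}\label{lem:index}
  If $X$ has a skipped $\ell_2$-decomposition with constant $C$, then
  $\Phi(X,\eps)\le 16C^2\eps^{-2}+1$ for all $\eps>0$.
\end{lem}

\begin{proof}
  Let $x_0\in s_\eps^n(B_X)$ and let $(P_m)$ be the partial sum projections.
  Given $x_{k-1}\in s_\eps^{n-k+1}(B_X)$, an integer $m$ and $\eta>0$, there is
  $x_k\in s_\eps^{n-k}(B_X)$ with $\norm{P_m(x_k-x_{k-1})}<\eta$ and
  $\norm{x_k-x_{k-1}}>\eps/2$. We can therefore choose $x_1,\dots,x_n$ so that
  the differences $x_k-x_{k-1}$ are as close as we wish to skipped blocks. Their
  sum has norm at most $2$, and so $C^{-1}\sqrt n\,\eps/2\le2$.
\end{proof}

We end this section with the obstruction mentioned in the introduction.

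\begin{prop}\label{prop:obstruction}
  If $B_X$ is the closed convex hull of its super $\Delta$-points, then $X$ has
  no equivalent AUC norm.
\end{prop}

\begin{proof}
  Suppose that $|\cdot|$ is such a norm, scaled so that $\sup_{x\in B_X}|x|=1$,
  and let $B\supset B_X$ be its unit ball. For small enough $\eps>0$ all super
  $\Delta$-points of $B_X$ belong to $s_\eps(B)$, hence to $(1-\delta)B$ for
  some $\delta>0$. Then $B_X\subset(1-\delta)B$, contrary to the scaling.
\end{proof}

\section{A twisted James tree space}
\label{sec:twisted}

In this section we construct the spaces used in the rest of the paper and
determine their block structure.

Let $T$ be the tree of finite words on $\{0,1\}$, ordered by extension, with
root $\emptyset$. The length $|t|$ is the \emph{level} of $t$, and concatenation
is written by juxtaposition. A \emph{segment} is a set
$[s,t]=\{v:s\le v\le t\}$, and $(s,t]=[s,t]\setminus\{s\}$. For functions on a
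countable set we write $\pair{f}{x}=\sum_vf(v)x(v)$, and $\norm{\cdot}_2$ is the
Euclidean norm. The space $JT$ is the completion of $c_{00}(T)$ under
\begin{equation*}
  \norm{f}_{JT}=\sup\Bigl\{\Bigl(\sum_j\pair{f}{\one_{S_j}}^2\Bigr)^{1/2}:
  S_1,\dots,S_m\text{ disjoint segments}\Bigr\},
\end{equation*}
and $JT_*$ is the closed span of the coordinate functionals in $JT^*$. We regard
the elements of $JT^*=(JT_*)^{**}$ as functions on $T$. Two known results will
be used.

\begin{thm}[Girardi \cite{Gir}]\label{thm:gir}
  The space $JT^*$, and hence its subspace $JT_*$, is AUC.
\end{thm}

\begin{thm}[Lindenstrauss--Stegall \cite{LS}]\label{thm:LS}
  Let $\mathcal B$ be the set of maximal chains of $T$. Every $\xi\in JT^*$ has
  a limit along each $\beta\in\mathcal B$. Taking these limits defines a norm
  one operator $JT^*\to\ell_2(\mathcal B)$ whose kernel is $JT_*$.
\end{thm}

A \emph{station} is either the root or a word of even length whose last but one
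letter is $1$. Let $\Sigma$ be the set of stations. For $w\in\{0,1\}^n$,
$n\ge0$, put $\hat w=0w_10w_2\cdots0w_n$. A station $s\ne\emptyset$ can be
written in exactly one way as
\begin{equation*}
  s=t\,\hat w\,1\,b,\qquad t\in\Sigma,\quad w\in\{0,1\}^n,\quad b\in\{0,1\}.
\end{equation*}
Here $t$ is the last station before $s$, and we denote it by $s^-$. We call
$[s^-,s]$ a \emph{passage}. Its \emph{label} and \emph{sign} are
\begin{equation*}
  \gamma(s)=(t,n)\qquad\text{and}\qquad\theta(s)=(-1)^b.
\end{equation*}
The point of this definition is that the label forgets $w$. The \emph{level} of
the label $\gamma(s)$ is defined to be $|s|=|t|+2n+2$.

Let $D\subset T$ be an infinite \emph{subtree}, that is, an infinite set
containing all initial parts of its elements. Let $\Gamma_D$ be the set of
labels of the passages contained in $D$, and let $V_D$ be the disjoint union of
$D$ and $\Gamma_D$. Each level of $V_D$ is finite. We denote by $(e_v)$ the unit
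vectors of $c_{00}(V_D)$ and by $P_I$ the restriction to the levels in an
interval $I$. For a segment $S\subset D$ put
\begin{equation*}
  x_S=\one_S+\sum_{[s^-,s]\subset S}\theta(s)\,e_{\gamma(s)}.
\end{equation*}
The sum records the complete passages in $S$, in the manner of Brooks' counting
quasimorphisms \cite{Bro}. The vectors $x_S$ and $e_\gamma$,
$\gamma\in\Gamma_D$, are called \emph{atoms}. If $(t,n)\in\supp x_S$, then
$t\in S$. So disjoint segments give disjointly supported atoms.

For $F,x\in c_{00}(V_D)$ define
\begin{align*}
  \norm{F}_*&=\sup\Bigl\{\Bigl(\sum_j\pair{F}{a_j}^2\Bigr)^{1/2}:
  a_1,\dots,a_m\text{ disjointly supported atoms}\Bigr\},\\
  \norm{x}&=\sup\{\pair{F}{x}:F\in c_{00}(V_D),\ \norm{F}_*\le1\},
\end{align*}
and let $X_D$ be the completion of $(c_{00}(V_D),\norm{\cdot})$. All unit
vectors are atoms, so
\begin{equation}\label{eq:basic}
  \norm{F}_2\le\norm{F}_*,\qquad\norm{x}_\infty\le\norm{x}\le\norm{x}_2,\qquad
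  \Bigl\Vert\sum_j\lambda_ja_j\Bigr\Vert\le\Bigl(\sum_j\lambda_j^2\Bigr)^{1/2}
\end{equation}
for disjointly supported atoms $a_j$. The projection $P_{[0,n]}$ maps an atom to
an atom or to $0$, so it is contractive for both norms. Hence the levels form a
monotone finite dimensional decomposition of $X_D$, and $\norm{F}_*$ is the norm
of $F$ in $X_D^*$. If $F$ vanishes on $\Gamma_D$, then
$\norm{F}_*=\norm{F}_{JT}$.

Let $H_D$ be the closed span of $\{e_\gamma:\gamma\in\Gamma_D\}$, and let $Qx$
be the restriction of $x$ to $D$, extended by $0$ to $T$.

\begin{thm}\label{thm:structure}
  Let $D$ be an infinite subtree of $T$.
  \begin{enumerate}
  \item\label{it:H} $\frac12\norm{u}_2\le\norm{u}\le\norm{u}_2$ for all $u\in H_D$.
  \item\label{it:Q} $Q$ induces an isometry of $X_D/H_D$ onto the subspace of
    $JT_*$ consisting of the functions supported on $D$.
  \item\label{it:skip} The levels form a skipped $\ell_2$-decomposition of
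    $X_D$ with constant $28$. The same is true in $JT_*$.
  \end{enumerate}
\end{thm}

The proof needs three lemmas. The first is the main tool, and the other two are
applications of it.

\begin{lem}\label{lem:trunc}
  Let $\emptyset\in\Pi\subset T$. For $s\in\Pi^\circ=\Pi\setminus\{\emptyset\}$
  let $\pi(s)$ be the last element of $\Pi$ before $s$. For every finitely
  supported $\sigma\colon\Pi^\circ\to\mathbb R$ there is
  $c\colon\Pi^\circ\to\mathbb R$ such that $|c|\le|\sigma|$,
  \begin{equation}\label{eq:tr1}
    \sum_{s\in\Pi^\circ}c(s)^2\le\sum_{t\in\Pi}\ \max_{\pi(s)=t}\sigma(s)^2,
  \end{equation}
  and, for every finite chain $A\subset\Pi^\circ$,
  \begin{equation}\label{eq:tr2}
    \sum_{s\in A}|\sigma(s)-c(s)|\le\max_{s\in A}|\sigma(s)|.
  \end{equation}
  Maxima over the empty set are taken to be $0$.
\end{lem}

\begin{proof}
  Put $\mu(s)=\max\{|\sigma(r)|:r\in\Pi,\ r>s\}$ and
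  \begin{equation*}
    c(s)=\sgn\sigma(s)\cdot\min\{|\sigma(s)|,\mu(s)\}.
  \end{equation*}
  Let $A=\{s_1<\dots<s_m\}$, let $\mu_i=\max_{j\ge i}|\sigma(s_j)|$ and let
  $\mu_{m+1}=0$. Since $\mu(s_i)\ge\mu_{i+1}$,
  \begin{equation*}
    |\sigma(s_i)-c(s_i)|=\bigl(|\sigma(s_i)|-\mu(s_i)\bigr)_+
    \le\bigl(|\sigma(s_i)|-\mu_{i+1}\bigr)_+=\mu_i-\mu_{i+1}.
  \end{equation*}
  Summing over $i$ gives \eqref{eq:tr2}.

  Now fix $\lambda>0$. If $|c(s)|>\lambda$, choose a minimal $s'\in\Pi$ among
  those with $s'>s$ and $|\sigma(s')|>\lambda$. Then $s$ is the largest
  $r\in\Pi^\circ$ with $r\le\pi(s')$ and $|\sigma(r)|>\lambda$. So the map
  $s\mapsto\pi(s')$ is injective, and
  \begin{equation*}
    \#\{s:|c(s)|>\lambda\}\le\#\Bigl\{t\in\Pi:\max_{\pi(s)=t}|\sigma(s)|>\lambda\Bigr\}.
  \end{equation*}
  Integrating against $2\lambda\,d\lambda$ gives \eqref{eq:tr1}.
\end{proof}

\begin{lem}\label{lem:extend}
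  Every $\varphi\in c_{00}(\Gamma_D)$ has an extension $G\in c_{00}(V_D)$ which
  vanishes on each level where $\varphi$ vanishes, and which satisfies
  \begin{equation*}
    \Bigl(\sum_k\norm{P_{I_k}G}_*^2\Bigr)^{1/2}\le2\norm{\varphi}_2
  \end{equation*}
  for all disjoint intervals $I_k$. In particular $\norm{G}_*\le2\norm{\varphi}_2$.
\end{lem}

\begin{proof}
  Apply Lemma~\ref{lem:trunc} with $\Pi=\Sigma\cap D$ and
  $\sigma(s)=\theta(s)\varphi(\gamma(s))$. Passages starting at different
  stations have different labels, so \eqref{eq:tr1} gives
  $\norm{c}_2\le\norm{\varphi}_2$. Extend $c$ and $\varphi$ by $0$ to $V_D$ and
  put $G=\varphi-c$. As $|c|\le|\sigma|$, and $s$ and $\gamma(s)$ have the same
  level, $G$ vanishes on the required levels.

  Let $I$ be an interval and $S\subset D$ a segment. Let $A$ be the chain of
  stations $s$ with $[s^-,s]\subset S$ and $|s|\in I$. Every station of $S$
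  other than the first one, say $s_0$, ends a passage contained in $S$. Thus
  \begin{equation*}
    \pair{P_IG}{x_S}=\sum_{s\in A}\bigl(\sigma(s)-c(s)\bigr)-(P_Ic)(s_0),
  \end{equation*}
  where the last term is absent if $S$ contains no station. By \eqref{eq:tr2},
  \begin{equation*}
    |\pair{P_IG}{a}|\le\max_{\supp a}|P_I\varphi|+\max_{\supp a}|P_Ic|
  \end{equation*}
  for $a=x_S$, and this is also true for $a=e_\gamma$. Therefore
  $\norm{P_IG}_*\le\norm{P_I\varphi}_2+\norm{P_Ic}_2$, and Minkowski's
  inequality finishes the proof.
\end{proof}

Skipped blockings of $JT_*$ go back to Bourgain and Rosenthal \cite{BR}. We need
the following dual estimate.

\begin{lem}\label{lem:glue}
  Let $I_1<n_1<I_2<\dots<n_{m-1}<I_m$, where the $I_k$ are non-empty finite
  intervals of levels, and let $f_k\in c_{00}(D)$ be supported on the levels in
  $I_k$. There is $c\in c_{00}(D)$, supported on the levels $n_1,\dots,n_{m-1}$,
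  with
  \begin{equation*}
    \Bigl\Vert\sum_kf_k-c\Bigr\Vert_{JT}\le4\Bigl(\sum_k\norm{f_k}_{JT}^2\Bigr)^{1/2}.
  \end{equation*}
\end{lem}

\begin{proof}
  Write $f=\sum_kf_k$ and $L^2=\sum_k\norm{f_k}_{JT}^2$. Let $\Pi$ consist of
  the root and the nodes of $D$ on the levels $n_k$. For $s\in\Pi$ of level
  $n_k$ put $\sigma(s)=\pair{f_k}{\one_{[\pi(s),s]}}$, and let $c$ be given by
  Lemma~\ref{lem:trunc}. Segments starting at distinct nodes of one level are
  disjoint, so \eqref{eq:tr1} gives $\norm{c}_2\le L$.

  Let $S\subset D$ be a segment and put $M_S=\max_k|\pair{f_k}{\one_S}|$. If $S$
  misses $\Pi^\circ$, then it meets the support of at most one $f_k$, and
  $|\pair{f-c}{\one_S}|\le M_S$. Otherwise let $s_1<\dots<s_r$ be the points of
  $S\cap\Pi^\circ$. The part of $S$ before $s_1$ and the part after $s_r$ each
  contribute at most $M_S$ to $|\pair{f}{\one_S}|$. For $i\ge2$ the part between
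  $s_{i-1}$ and $s_i$ contributes $\sigma(s_i)$, and $|\sigma(s_i)|\le M_S$. By
  \eqref{eq:tr2},
  \begin{equation*}
    |\pair{f-c}{\one_S}|\le2M_S+\sum_{i\ge2}|\sigma(s_i)-c(s_i)|+|c(s_1)|
    \le3M_S+\max_S|c|.
  \end{equation*}
  For disjoint segments $S_j$ we have
  $\sum_jM_{S_j}^2\le\sum_k\sum_j\pair{f_k}{\one_{S_j}}^2\le L^2$. Hence
  $\norm{f-c}_{JT}\le3L+\norm{c}_2\le4L$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
  \ref{it:H} follows from \eqref{eq:basic} and Lemma~\ref{lem:extend}.

  \ref{it:Q}. Restriction to a subtree is contractive on $JT$. So, on the levels
  at most $n$, the adjoint of $Q$ is the inclusion of the functions on $D$ with
  $\norm{\cdot}_{JT}$ into the functions on $V_D$ with $\norm{\cdot}_*$. This
  inclusion is isometric. Hence $Q$ is a metric surjection on these finite
  dimensional spaces, and by density on the completions. If $Qx=0$, then
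  $x=\lim_nP_{[0,n]}x\in H_D$.

  \ref{it:skip}. If $a$ is an atom and $I$ an interval, then $P_Ia=a'\pm a''$,
  where each of $a'$, $a''$ is $0$ or an atom supported in $\supp P_Ia$. Indeed,
  for $a=x_S$ let $a'=x_{S'}$, where $S'$ is the part of $S$ on the levels in
  $I$. At most one passage of $S$ starts before $I$ and ends in $I$, and $a''$
  is the unit vector of its label. It follows that
  $(\sum_k\norm{P_{I_k}F}_*^2)^{1/2}\le2\norm{F}_*$ for disjoint intervals
  $I_k$. By duality the upper estimate holds with constant $2$.

  Now let $x_1,\dots,x_m$ be skipped blocks, supported on intervals
  $I_1<n_1<\dots<n_{m-1}<I_m$, and put $L^2=\sum_k\norm{x_k}^2$. Since
  $\norm{P_{I_k}}\le2$, there are $F_k$ supported on the levels in $I_k$ with
  $\pair{F_k}{x_k}=\norm{x_k}^2$ and $\norm{F_k}_*\le2\norm{x_k}$. Let $\varphi$
  be the restriction of $\sum_kF_k$ to $\Gamma_D$. Then $\norm{\varphi}_2\le2L$
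  by \eqref{eq:basic}. Let $G=\sum_kP_{I_k}G$ be the extension given by
  Lemma~\ref{lem:extend}. The functions $f_k=F_k-P_{I_k}G$ vanish on $\Gamma_D$,
  and
  \begin{equation*}
    \Bigl(\sum_k\norm{f_k}_{JT}^2\Bigr)^{1/2}\le2L+4L=6L.
  \end{equation*}
  Take $c$ from Lemma~\ref{lem:glue} and put
  \begin{equation*}
    F=\sum_kF_k-c=G+\Bigl(\sum_kf_k-c\Bigr).
  \end{equation*}
  Then $\norm{F}_*\le4L+24L=28L$. As $c$ lives on the skipped levels,
  $\pair{F}{\sum_kx_k}=L^2$. Hence $\norm{\sum_kx_k}\ge L/28$.

  For $JT_*$ the same proof applies with $a''=0$ and $G=0$.
\end{proof}

\section{Delta-points and Huff's problem}
\label{sec:huff}

In this section we work with the full tree and write $X=X_T$. Our main result is
the following.

\begin{thm}\label{thm:huff}
  The space $X$ has separable dual, and there is a constant $C$ with
  $\Phi(X,\eps)\le C\eps^{-2}$ for all $\eps\in(0,1]$. No equivalent norm on $X$
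  is AMUC. In particular no equivalent norm on $X$ is AUC or UKK.
\end{thm}

The idea is that in an average of paths through all passages with a given label
and sign, the part lying in the tree spreads out, while the label keeps
coefficient $\pm1$. This gives a weakly null step of norm one. A further step of
this size becomes available once the average has been split into its terms. Such
splittings are invisible to the index, but every norm is convex and must take
them into account.

For $t\in\Sigma$ and $n\ge0$, let $E^\pm(t,n)$ be the set of the $2^n$ stations
$s$ with $\gamma(s)=(t,n)$ and $\theta(s)=\pm1$. For such $s$,
\begin{equation}\label{eq:path}
  x_{[\emptyset,s]}=x_{[\emptyset,t]}+\one_{(t,s]}\pm e_{(t,n)}.
\end{equation}
Put
\begin{equation*}
  m_{t,n}=2^{-n}\sum_{w\in\{0,1\}^n}\one_{(t,t\hat w]}.
\end{equation*}
For $1\le j\le n$, this function equals $2^{1-j}$ at $2^{j-1}$ nodes of level
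$|t|+2j-1$, and $2^{-j}$ at $2^j$ nodes of level $|t|+2j$. These nodes do not
depend on $n$, and the function vanishes elsewhere. So $m_{t,n}$ converges in
$\ell_2(T)$, hence in $X$, to a vector $m_t$, and
\begin{equation*}
  \norm{m_{t,n}}_2^2\le\norm{m_t}_2^2=3,\qquad\norm{m_t-m_{t,n}}_2^2=3\cdot2^{-n}.
\end{equation*}
The $m_t$ have disjoint supports, because $t$ is the last station before any
point of $\supp m_t$. Finally put
\begin{equation*}
  y_t=x_{[\emptyset,t]}+m_t\qquad(t\in\Sigma).
\end{equation*}
By \eqref{eq:basic}, $1\le\norm{y_t}\le1+\sqrt3$.

\begin{lem}\label{lem:average}
  For every $t\in\Sigma$ the sequence $(e_{(t,n)})_n$ is normalized and weakly
  null, and for both signs
  \begin{equation*}
    \Bigl\Vert 2^{-n}\sum_{s\in E^\pm(t,n)}y_s-\bigl(y_t\pm e_{(t,n)}\bigr)\Bigr\Vert\le4\cdot2^{-n/2}.
  \end{equation*}
\end{lem}

\begin{proof}
  The first statement follows from \eqref{eq:basic} and
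  Theorem~\ref{thm:structure}\ref{it:H}. Write $s\in E^\pm(t,n)$ as
  $t\hat w1b$. By \eqref{eq:path} the vector to be estimated is
  \begin{equation*}
    (m_{t,n}-m_t)+2^{-n}\sum_{s\in E^\pm(t,n)}\bigl(\one_{(t\hat w,s]}+m_s\bigr).
  \end{equation*}
  The $2^n$ terms of the sum are disjointly supported and have Euclidean norm
  $\sqrt5$. So the Euclidean norm of this vector is at most
  $(\sqrt3+\sqrt5)2^{-n/2}$, and \eqref{eq:basic} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:huff}]
  The first sentence follows from Theorem~\ref{thm:structure}\ref{it:skip} and
  Lemma~\ref{lem:index}. Let $|\cdot|$ be an equivalent norm, with midpoint
  modulus $\tilde\delta$. Put $M=\sup_{t\in\Sigma}|y_t|\in(0,\infty)$ and
  $\tau=M^{-1}\inf_\gamma|e_\gamma|>0$. By \eqref{eq:mid} and
  Lemma~\ref{lem:average}, for every $t\in\Sigma$,
  \begin{equation*}
    \bigl(1+\tilde\delta(\tau)\bigr)|y_t|\le\liminf_n\max_\pm|y_t\pm e_{(t,n)}|\le M.
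  \end{equation*}
  Taking the supremum over $t$ gives $\tilde\delta(\tau)=0$.
\end{proof}

By Theorems~\ref{thm:structure} and \ref{thm:gir}, the subspace $H_T$ is
isomorphic to $\ell_2$ and the quotient $X/H_T=JT_*$ is AUC. This gives the
following.

\begin{cor}
  Having an equivalent AUC norm is not a three-space property. The same holds
  for UKK norms and for AMUC norms.
\end{cor}

Next we show that $X$ meets the obstruction of
Proposition~\ref{prop:obstruction}. The functionals in Claim~1 below are
modelled on those used in \cite{AALMPPV} to produce one $\Delta$-point in
$\ell_2$.

\begin{thm}\label{thm:delta}
  The space $X$ has an equivalent norm whose unit ball is the closed convex hull
  of points which are both Daugavet-points and super $\Delta$-points.
\end{thm}

\begin{proof}
  Fix a countable dense set of finitely supported vectors in $\frac13B_X$ which
  contains $0$. Let $(z_j)_{j\ge0}$ list each of them infinitely often, in such
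  a way that $z_j$ is supported on the levels at most $j$. Let $\Sigma_j$ be the
  set of stations $t\neq\emptyset$ such that all passages in $[\emptyset,t]$
  have sign $+1$ and the first one has label $(\emptyset,j)$. Put
  \begin{equation*}
    p_t=z_j+y_t-y_\emptyset\qquad(j\ge0,\ t\in\Sigma_j),
  \end{equation*}
  and let $B$ be the closed convex hull of all the vectors $\pm p_t$. For
  $t=\emptyset$ or $t\in\bigcup_j\Sigma_j$, let $q_{t,n}\in B$ be the average of
  the $p_s$ with $s\in E^+(t,n)$.

  By Lemma~\ref{lem:average}, $q_{\emptyset,j}-z_j\to0$ weakly. So $B$ contains
  every $z_j$, and hence $\frac13B_X$. Being bounded and symmetric, $B$ is the
  unit ball of an equivalent norm $|\cdot|$. The same lemma shows that
  $q_{t,n}\to p_t$ weakly for $t\in\Sigma_j$.

  Write $a_j$ for the coordinate functional of the label $(\emptyset,j)$. For
  $s\in\Sigma_i$ we have $a_j(p_s)=0$ if $i<j$, $a_j(p_s)=1$ if $i=j$, and
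  $a_j(p_s)=a_j(z_i)\in[-\frac13,\frac13]$ if $i>j$. So $|a_j|\le1$ on $B$, and
  every $p_t$ has norm one.

  \medskip
  \textbf{Claim 1.} If $r,t\in\Sigma_j$, then $|p_t+p_r|=2$, and
  $|p_t-q_{r,n}|=2$ for all large $n$.
  \medskip

  The first equality is witnessed by $a_j$. For the second, let
  $g=a_j-2e_{(r,n)}^*$, where $e_{(r,n)}^*$ is the coordinate functional. If
  $s\in\Sigma_j$, then $g(p_s)=-1$ when $[\emptyset,s]$ contains a passage
  labelled $(r,n)$, and $g(p_s)=1$ otherwise. If $s\in\Sigma_i$ with $i\ne j$,
  then $|g(p_s)|=|g(z_i)|\le3\norm{z_i}_\infty\le1$. Thus $|g|\le1$ on $B$.
  Moreover $g(q_{r,n})=-1$, and $g(p_t)=1$ for large $n$.

  \medskip
  \textbf{Claim 2.} If $t\in\Sigma_j$ and $r\in\Sigma_i$ with $i\ne j$, then
  $|p_t\pm p_r|=2$.
  \medskip

  By symmetry we may assume that $j<i$. Let $g=a_j+\kappa a_i$, where
  $\kappa=\pm1-a_j(z_i)$. Then $g(p_s)=1$ for $s\in\Sigma_j$ and $g(p_s)=\pm1$
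  for $s\in\Sigma_i$. For $s\in\Sigma_l$ with $l\ne i,j$ we have
  $|g(p_s)|=|g(z_l)|\le\frac13(1+\frac43)<1$. So $|g|\le1$ on $B$ and
  $g(p_t\pm p_r)=2$.

  \medskip
  Claim~1 with $r=t$ shows that $p_t$ is a super $\Delta$-point. By the two
  claims, every $\pm p_r$ lies in the weak closure of
  $\{p\in B:|p_t-p|=2\}$. The closed convex hull of this set is therefore $B$,
  and $p_t$ is a Daugavet-point.
\end{proof}

\begin{rem}
  A renorming of $L_\infty[0,1]$ whose ball is generated by super
  $\Delta$-points and has relatively weakly open subsets of arbitrarily small
  diameter was given in \cite{Cob}. In $X$ every non-empty bounded set has such
  subsets, since the index is finite at every scale. By
  Proposition~\ref{prop:obstruction}, the direct sum $\ell_2\oplus JT_*$ has no
  norm as in Theorem~\ref{thm:delta}.
\end{rem}

\section{Separable dual spaces}
\label{sec:dual}

Every slice of the ball in Theorem~\ref{thm:delta} has diameter $2$, so $X$
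fails the RNP. We now show that Huff's problem has a negative answer even among
separable dual spaces. So the weak$^*$ index in \cite{KOS} cannot be replaced by
the weak one, even if only a UKK norm is asked for.

\begin{thm}\label{thm:dual}
  There is a Banach space $Z$ with the following properties.
  \begin{enumerate}
  \item\label{it:Z1} $Z$ has a skipped $\ell_2$-decomposition. In particular
    $\Phi(Z,\eps)=O(\eps^{-2})$ as $\eps\to0$.
  \item\label{it:Z2} $Z^{**}$ is the direct sum of $Z$ and a copy of $\ell_2$.
    In particular $Z$ is isomorphic to a separable dual space and has the RNP.
  \item No equivalent norm on $Z$ is AMUC, AUC or UKK.
  \end{enumerate}
\end{thm}

We use subtrees with only countably many infinite branches. For $N\ge1$ let
$D_N$ be the set of initial parts of the words $v_1v_2\cdots v_N$, where each
$v_i$ has the form
\begin{equation*}
  \hat w\,0^{2l}\,1\,b,\qquad w\in\{0,1\}^N,\quad l\ge0,\quad b\in\{0,1\}.
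\end{equation*}
The stations of $D_N$ are the words $v_1\cdots v_j$ with $0\le j\le N$, and we
call $j$ the \emph{generation}. With the next section in mind, we consider a
family of equivalent norms on $X_{D_N}$. Write $H=H_{D_N}$ and put
\begin{equation*}
  \norm{x}_0=\inf_{u\in H}\bigl(\norm{x-u}+\tfrac12\norm{u}_2\bigr).
\end{equation*}
By Theorem~\ref{thm:structure} we have
$\frac12\norm{x}\le\norm{x}_0\le\norm{x}$, and $\norm{u}_0=\frac12\norm{u}_2$ for
$u\in H$.

Let $Ux$ be the restriction of $x$ to the labels. A segment of $D_N$ contains at
most $N$ passages. By the Cauchy--Schwarz inequality,
$\norm{\varphi}_*\le\sqrt N\norm{\varphi}_2$ for $\varphi$ supported on the
labels, and so $\norm{Ux}_2\le\sqrt N\norm{x}$. For $0<\alpha\le1$, let
$Z(\alpha,N)$ be $X_{D_N}$ with the norm
\begin{equation}\label{eq:newnorm}
  \norm{x}_{\alpha,N}^2=\norm{Qx}^2+\alpha^2\norm{x}_0^2+\frac{\alpha^2}{N}\norm{Ux}_2^2.
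\end{equation}
Then
\begin{equation}\label{eq:compare}
  \norm{x}_{\alpha,N}^2\le3\norm{x}^2\qquad\text{and}\qquad
  \norm{x}_{\alpha,N}^2\le\norm{Qx}^2+5\alpha^2\norm{x}_0^2.
\end{equation}

\begin{lem}\label{lem:sum}
  For all sequences $(\alpha_k)\subset(0,1]$ and $(N_k)\subset\mathbb N$, the
  space $E=\bigl(\bigoplus_{k\ge1}Z(\alpha_k,N_k)\bigr)_{\ell_2}$ has properties
  \ref{it:Z1} and \ref{it:Z2} of Theorem~\ref{thm:dual}.
\end{lem}

\begin{proof}
  The maps $Q$ and $U$ preserve levels. So by
  Theorem~\ref{thm:structure}\ref{it:skip}, each of the three seminorms in
  \eqref{eq:newnorm} satisfies the two $\ell_2$ estimates with an absolute
  constant. Place level $n$ of the $k$-th summand in position $n+k$. This gives
  a finite dimensional decomposition of $E$. Its blocks and skipped blocks are
  of the same kind in each summand, so it is a skipped $\ell_2$-decomposition.

  For \ref{it:Z2}, consider first a single space $Y=Z(\alpha,N)$. Call a
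  \emph{ray} a set $\rho=\{t\hat w0^i:i\ge0\}$, where $t\in D_N$ is a station of
  generation less than $N$ and $w\in\{0,1\}^N$. The rays are disjoint and contain
  no station. Each infinite maximal chain of $D_N$ ends in exactly one ray, and
  we identify it with this ray. Let $\mathcal R$ be the countable set of rays.

  For $\xi\in Y^{**}$, the function $Q^{**}\xi\in JT^*$ is supported on $D_N$.
  By Theorem~\ref{thm:LS}, its limits along the rays define an operator
  $\Lambda\colon Y^{**}\to\ell_2(\mathcal R)$ of norm at most $1$, which
  vanishes on $Y$. Conversely, if $\Lambda\xi=0$, then $Q^{**}\xi\in JT_*$, and
  so $Q^{**}\xi=Qx$ for some $x\in Y$. Since $Q$ has closed range and $H$ is
  reflexive, $\xi-x\in\ker Q^{**}=H^{\perp\perp}=H$. Thus $\ker\Lambda=Y$.

  For $\lambda\in\ell_2(\mathcal R)$, the vectors
  $\sum_\rho\lambda_\rho P_{[0,n]}\one_\rho$ are finite combinations of
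  disjointly supported atoms. By \eqref{eq:basic} and \eqref{eq:compare} they
  have norm at most $\sqrt3\norm{\lambda}_2$ in $Y$. The decomposition is
  shrinking, so they converge weak$^*$ to some $R\lambda\in Y^{**}$. We have
  $\norm{R}\le\sqrt3$ and $\Lambda R\lambda=\lambda$.

  These bounds do not depend on $\alpha$ and $N$. Taking $\ell_2$-sums, we get
  an operator from $E^{**}$ onto $\ell_2$ with kernel $E$ and a bounded linear
  right inverse. So $E^{**}=E\oplus M$ with $M$ isomorphic to $\ell_2$. A
  reflexive subspace of a dual space is weak$^*$ closed, so $E$ is isomorphic to
  the dual space $E^{**}/M$. As $E$ is separable, it has the RNP.
\end{proof}

\begin{lem}\label{lem:bad}
  Let $E$ be a Banach space containing $Z(\alpha,N)$ isometrically, and let
  $|\cdot|$ be a norm on $E$ with $\norm{x}_E\le|x|\le A\norm{x}_E$. Then the
  midpoint modulus of $|\cdot|$ satisfies
  \begin{equation*}
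    \tilde\delta\Bigl(\frac{\alpha}{10A}\Bigr)\le\frac{11A}{N}.
  \end{equation*}
\end{lem}

\begin{proof}
  For a station $t\in D_N$, put $y'_t=x_{[\emptyset,t]}+m'_t$, where
  $m'_t=m_{t,N}$ if the generation of $t$ is less than $N$, and $m'_t=0$
  otherwise. Since $\sqrt3(1+\sqrt3)<5$, we get from \eqref{eq:basic},
  \eqref{eq:newnorm} and \eqref{eq:compare} that
  \begin{equation}\label{eq:sizes}
    1\le\norm{Qy'_t}\le|y'_t|\le5A,\qquad|e_\gamma|\ge\alpha\norm{e_\gamma}_0=\alpha/2.
  \end{equation}

  Let $t$ have generation $j<N$, let $n\ge N$, and fix a sign. The set
  $E^\pm(t,n)\cap D_N$ consists of one station $s_w>t\hat w$ for each
  $w\in\{0,1\}^N$, and these have generation $j+1$. By \eqref{eq:path},
  \begin{equation*}
    2^{-N}\sum_wy'_{s_w}-\bigl(y'_t\pm e_{(t,n)}\bigr)
    =2^{-N}\sum_w\one_{(t\hat w,s_w]}+2^{-N}\sum_wm'_{s_w}.
  \end{equation*}
  The segments $(t\hat w,s_w]$ are disjoint and contain no passage, so their
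  indicators are atoms. The $m'_{s_w}$ are disjointly supported, with Euclidean
  norms at most $\sqrt3$. By \eqref{eq:basic}, the right-hand side has norm at
  most $(1+\sqrt3)2^{-N/2}$ in $X_{D_N}$. So its $|\cdot|$-norm is at most
  $5A2^{-N/2}$.

  Let $M_j$ be the supremum of $|y'_t|$ over generation $j$, and let
  $\delta=\tilde\delta(\alpha/(10A))$. The sequence $(e_{(t,n)})_{n\ge N}$ is
  weakly null, so \eqref{eq:mid} and \eqref{eq:sizes} give
  \begin{equation*}
    |y'_t|+\delta\le(1+\delta)|y'_t|\le M_{j+1}+5A2^{-N/2}.
  \end{equation*}
  Take the supremum over $t$ and sum over $j<N$. We obtain
  \begin{equation*}
    N\delta\le M_N+5AN2^{-N/2}\le5A\bigl(1+N2^{-N/2}\bigr)\le11A.\qedhere
  \end{equation*}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dual}]
  Let $Z=\bigl(\bigoplus_kZ(1,k)\bigr)_{\ell_2}$. Lemma~\ref{lem:sum} gives
  \ref{it:Z1} and \ref{it:Z2}. A multiple of any equivalent norm satisfies the
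  hypothesis of Lemma~\ref{lem:bad} for some $A$. So
  $\tilde\delta(1/(10A))\le11A/k$ for all $k$, and the norm is not AMUC. As
  $Z^*$ is separable, it is neither AUC nor UKK.
\end{proof}

\section{Moduli of power type}
\label{sec:power}

We finally show that an AUC modulus cannot in general be improved by renorming
to any rate given in advance.

\begin{thm}\label{thm:power}
  Let $\psi\colon(0,1]\to(0,\infty)$ be non-decreasing. There is an AUC Banach
  space $W$, with properties \ref{it:Z1} and \ref{it:Z2} of
  Theorem~\ref{thm:dual}, such that the moduli of every equivalent norm on $W$
  satisfy
  \begin{equation*}
    \bar\delta(\tau)\le\tilde\delta(\tau)=o(\psi(\tau))\qquad(\tau\to0).
  \end{equation*}
  In particular, for $\psi(\tau)=e^{-1/\tau}$, no equivalent norm on $W$ has a
  modulus of asymptotic convexity of power type.
\end{thm}

For small $\alpha$, the space $Z(\alpha,N)$ behaves at scales much larger than
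$\sqrt\alpha$ like a direct sum of $\ell_2$ and a subspace of $JT_*$, whatever
the value of $N$. Bringing a twisted sum close to a direct sum by giving most of
the weight to the quotient is a known device, see \cite{KO}. We first record two
standard facts. The second is of the kind considered in \cite{Par}.

\begin{lem}\label{lem:ukk}
  Let $\tau>0$.
  \begin{enumerate}
  \item\label{it:gain} If $Y$ is UKK, there is $\eta>0$ such that
    $\norm{x}^2+\eta\le\limsup_n\norm{x_n}^2$ whenever $(x_n)\subset B_Y$
    converges weakly to $x$ and $\norm{x_n-x}\ge\tau$ for all $n$.
  \item\label{it:l2sum} If the spaces $Y_k$ all have $K(\tau/2,\delta)$ for one
    $\delta\in(0,1)$, then their $\ell_2$-sum has $K(\tau,\delta')$ for some
    $\delta'>0$.
  \end{enumerate}
\end{lem}

\begin{proof}
  \ref{it:gain}. Let $Y$ have $K(\tau/2,\delta)$ and put
  $r=\limsup_n\norm{x_n}\in[\tau/2,1]$. Dividing by numbers slightly larger than
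  $r$, we get $\norm{x}\le(1-\delta)r$. So $\eta=\delta\tau^2/4$ works.

  \ref{it:l2sum}. Let $x_n\to x$ weakly in the unit ball of the sum, with
  $\norm{x_n-x}\ge\tau$. Suppose that $1-\norm{x}^2<\eta\le\tau^2/16$. It is
  enough to show that $\eta\ge\delta\tau^2/8$.

  Choose $m$ with $\sum_{k\le m}\norm{x(k)}^2>1-\eta$. For large $n$ the same
  holds for $x_n$, so $\sum_{k>m}\norm{x_n(k)-x(k)}^2\le4\eta\le\tau^2/4$.
  Passing to a subsequence, let $r_k=\lim_n\norm{x_n(k)}$ and
  $d_k=\lim_n\norm{x_n(k)-x(k)}$ for $k\le m$. Then
  \begin{equation*}
    \norm{x(k)}\le r_k,\qquad d_k\le2r_k,\qquad\sum_{k\le m}r_k^2\le1,\qquad
    \sum_{k\le m}d_k^2\ge\tfrac34\tau^2.
  \end{equation*}
  Let $J=\{k\le m:d_k>\tau r_k/2\}$. Then $\sum_{k\in J}d_k^2\ge\tau^2/2$, and
  so $\sum_{k\in J}r_k^2\ge\tau^2/8$. For $k\in J$, property $K(\tau/2,\delta)$
  gives $\norm{x(k)}\le(1-\delta)r_k$. Hence
  $1-\eta<\sum_{k\le m}\norm{x(k)}^2\le1-\delta\tau^2/8$.
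\end{proof}

\begin{lem}\label{lem:good}
  Every space $Z(\alpha,N)$ is UKK. Moreover, for every $\tau>0$ there are
  $\alpha_0>0$ and $\delta>0$ such that $Z(\alpha,N)$ has $K(\tau,\delta)$ for
  all $\alpha\le\alpha_0$ and all $N$.
\end{lem}

\begin{proof}
  Let $x_n\to x$ weakly in the unit ball of $Z(\alpha,N)$, with
  $\norm{x_n-x}_{\alpha,N}\ge\tau$. Say that one of the three terms of
  \eqref{eq:newnorm} \emph{drops by $\eta$} if its upper limit along $(x_n)$
  exceeds its value at $x$ by at least $\eta$. The other two terms are weakly
  lower semicontinuous, so in that case $\norm{x}_{\alpha,N}^2\le1-\eta$.

  Given $z\in X_{D_N}$, choose $z'$ with $z-z'\in H$ and
  $\norm{z'}\le2\norm{Qz}$. Then
  \begin{equation*}
    \norm{z}\le\norm{z'}+\norm{U(z-z')}_2\le2(1+\sqrt N)\norm{Qz}+\norm{Uz}_2.
  \end{equation*}
  So, along a subsequence, one of $\norm{Q(x_n-x)}$ and
  $\alpha N^{-1/2}\norm{U(x_n-x)}_2$ is bounded below by a positive constant
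  depending only on $\tau$, $\alpha$ and $N$. Both $JT_*$ and $\ell_2$ are UKK.
  By Lemma~\ref{lem:ukk}\ref{it:gain}, the first or the third term drops by a
  positive amount depending only on these parameters. Thus $Z(\alpha,N)$ is UKK.

  We turn to the uniform statement. If $\norm{Q(x_n-x)}\ge\tau/2$ for infinitely
  many $n$, then the first term drops by a positive amount depending only on
  $\tau$. Otherwise, by \eqref{eq:compare},
  $\alpha\norm{x_n-x}_0\ge\tau/3$ for large $n$. Since
  $\dist(x_n,H)=\norm{Qx_n}\le1$ in $X_{D_N}$, there are $u_n\in H$ with
  $\norm{\alpha x_n-u_n}_0\le2\alpha$. Passing to a subsequence, we may assume
  that $u_n\to u$ weakly, and then $\norm{\alpha x-u}_0\le2\alpha$. The space
  $(H,\norm{\cdot}_0)$ is a Hilbert space. So, for $\alpha\le\tau/12$,
  \begin{equation*}
    \limsup_n\norm{u_n}_0^2-\norm{u}_0^2=\limsup_n\norm{u_n-u}_0^2\ge(\tau/3-4\alpha)^2.
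  \end{equation*}
  Since $\norm{\alpha x_n}_0\le1$ and $\norm{\alpha x}_0\le1$, replacing $u_n$
  by $\alpha x_n$ or $u$ by $\alpha x$ changes the squared norm by at most
  $8\alpha$. Hence the second term drops by $(\tau/3-4\alpha)^2-16\alpha$. This
  is at least $\tau^2/10$ when $\alpha$ is below a threshold depending only on
  $\tau$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:power}]
  Choose integers $N_k\ge k/\psi(4^{-k-1})$ and put
  \begin{equation*}
    W=\Bigl(\bigoplus_{k\ge1}Z(2^{-k},N_k)\Bigr)_{\ell_2}.
  \end{equation*}
  Lemma~\ref{lem:sum} gives \ref{it:Z1} and \ref{it:Z2}. Fix $\tau>0$. By
  Lemma~\ref{lem:good}, all but finitely many summands have $K(\tau/2,\delta)$
  with a common $\delta$, and the remaining ones are UKK. After decreasing
  $\delta$ we can apply Lemma~\ref{lem:ukk}\ref{it:l2sum}. So $W$ is UKK, and it
  is AUC because $W^*$ is separable.

  Now let $|\cdot|$ be an equivalent norm, scaled so that
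  $\norm{x}_W\le|x|\le A\norm{x}_W$. Let $4^{-k-1}<\tau\le4^{-k}$, where
  $2^k\ge10A$. Then $\tau\le2^{-k}/(10A)$, and Lemma~\ref{lem:bad} yields
  \begin{equation*}
    \tilde\delta(\tau)\le\frac{11A}{N_k}\le\frac{11A}{k}\,\psi(4^{-k-1})\le\frac{11A}{k}\,\psi(\tau).
  \end{equation*}
  Since $k\to\infty$ as $\tau\to0$, the proof is complete.
\end{proof}

The dual of an AUS space has an equivalent norm with a modulus of asymptotic
convexity of power type \cite{KOS,Raja}, and such an estimate passes to infinite
dimensional subspaces. So duality does not account for all AUC spaces, even
under strong additional assumptions.

\begin{cor}
  There is an AUC space, isomorphic to a dual space and with separable bidual,
  which does not embed isomorphically into the dual of any AUS space.
\end{cor}

Our examples rely on paths of increasing length, which form weakly Cauchy
sequences without a weak limit. We do not know the answer to the following.

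\begin{quest}
  Let $Y$ be a weakly sequentially complete Banach space, for instance a
  subspace of $L_1[0,1]$, with $\Phi(Y,\eps)<\infty$ for all $\eps>0$. Does $Y$
  have an equivalent AUC norm?
\end{quest}

\end{document}
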